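\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\floatstyle{boxed}
\newfloat{Protocol}{H}{pro}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\lift}[1]{[\![ #1 ]\!]}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\agr}{\mathsf{agr}}
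\newcommand{\MP}{\mathsf{MP}}
\newcommand{\vs}{\vec{\sigma}}
\newcommand{\vb}{\vec{b}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\title{Linear Operators: Sharper Lower Bounds\\ and Non-Linear Upper Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $M\in\F_2^{m\times n}$. We ask how many probes $t$ are needed to compute $\ip{M_i,X}$ from an arbitrary $s$-bit encoding of $X\in\F_2^n$. Ko (2025) proved $t\ge\Omega(\min\{\log(m/s),\,n/\log s\})$ for a random $M$, as a step toward the conjecture that non-linear pre-processing is of little use for most linear operators. We improve both terms: for $n\le s\le m/16$,
\[
t\ge\Omega\big(\min\{\log(m/s)+\log\nu,\ \nu\}\big),\qquad \nu=\frac{n}{\log(2s/n)}.
\]
We then show that the conjecture is false. For all $\eps,c>0$ and a large enough polynomial $m$, \emph{every} operator has a data structure with $s\le m/n^c$ and $t\le n^\eps$. With linear pre-processing, a random operator needs $\Omega(n/\log n)$ probes.

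The same construction computes every $n\times n$ operator by a depth-2 circuit with arbitrary gates and $O(n^{2-\delta})$ wires, for a constant $\delta>0$. Its width and degree are both at most $n^{1-\delta}$. This disproves two conjectures of Jukna and Schnitger.

Finally, we show that the Multiphase Communication Game for Inner Product has complexity $\Theta(\log(nm/s))$ when $m\ge 2^{n^\gamma}$ and $16\le m/s\le 2^{n^{\gamma'}}$. Here $\gamma>0$ is any constant and $\gamma'>0$ depends on $\gamma$.
\end{abstract}

\section{Introduction}

This paper is about the following question.
\begin{quote}
Is a typical linear operator as hard for non-linear algorithms as it is for linear ones?
\end{quote}
For linear algorithms, counting determines the complexity. A random $n\times n$ operator over $\F_2$ needs $\Theta(n^2/\log n)$ wires in a circuit of parity gates (see \cite{Lup56,JS10}). Jukna and Schnitger \cite{JS10,JS11} conjectured that arbitrary gates do essentially no better in depth 2.

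The question has a counterpart in the cell-probe model \cite{Yao81,DGW19}. A matrix $M\in\F_2^{m\times n}$ is fixed, and an input $X\in\F_2^n$ is pre-processed into $s$ one-bit cells. Query $i$ must return $\ip{M_i,X}$ after reading $t$ cells. If every cell holds a linear form in $X$ and $s\le m/2$, then a random $M$ needs $t\ge\Omega(n/\log s)$ (Proposition~\ref{prop:linear}). The folklore conjecture is that a comparable bound holds for all pre-processing.

We strengthen the known lower bound for general pre-processing, and we disprove the conjecture both for data structures and for circuits.

\paragraph{Previous Results}
Miltersen \cite{Mil93} proved nearly optimal lower bounds for random \emph{non-linear} problems. His argument fails for linear problems, because a row of $M$ has only $n$ bits while a query algorithm may have $2^t$. Cell sampling \cite{Sie04,Lar12} gives $t\ge\Omega(\log(m/n)/\log(s/n))$; see \cite{KPI25,GLY25} for recent refinements. This is a constant when $s=m^{\Omega(1)}$ and $s\ge n^{1+\Omega(1)}$.

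Ko \cite{Ko25} went further for random operators. He showed that every $\cS\subseteq\F_2^n$ contains $m$ rows with no data structure of space $s$ and time $t$, provided that
\begin{equation}\label{eq:ko-hyp}
m\ge\omega(s\cdot 2^{3t})\qquad\text{and}\qquad \log|\cS|\ge 40\,t\log s .
\end{equation}
(This is the sharper of the two versions stated there.) For $\cS=\F_2^n$ it gives
\begin{equation}\label{eq:ko}
t\ge\Omega(\min\{\log(m/s),\ n/\log s\}).
\end{equation}
We know of no later improvement of \eqref{eq:ko}. On the other side, Kedlaya and Umans \cite{KU11} gave non-linear data structures for polynomial evaluation that have no known linear counterpart. We know of no earlier result of this kind for a random operator.

\subsection{Further Connections}

\subsubsection{The Multiphase Communication Game}

Ko's argument applies to a stronger model, introduced by \Patrascu\ \cite{Pat10} for Set Disjointness.

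\begin{definition}[Multiphase Game for Inner Product]
Merlin sees $(M,X)$, Alice sees $(M,i)$, and Bob sees $(X,i)$. Merlin privately sends Bob a string $U\in\{0,1\}^s$. Alice and Bob then run a deterministic protocol whose last bit must be $\ip{M_i,X}$. We write $\MP(m,n,s)$ for the least worst-case number of bits they exchange.
\end{definition}

A data structure gives a protocol in which $U$ is the memory, Alice sends addresses, and Bob returns their contents. \Patrascu\ conjectured a polynomial lower bound for his game. Such bounds are known for restricted protocols \cite{KW20,DL20}, and restricted games underlie Ko's recent dynamic lower bounds \cite{Ko26a,Ko26b}. For the unrestricted game, the bound in \cite{Ko25} grows as $\log(m/s)$, and the target discussed there is $(m/s)^{\Omega(1)}$.

\subsubsection{Other Connections}

The closest precursor of our upper bound comes from index coding \cite{BBJK11}. Lubetzky and Stav \cite{LS09} showed that non-linear index codes can be far shorter than linear ones, by computing in a different characteristic. In circuit language, they show that non-linear gates help to compute the \emph{identity} operator under one prescribed wiring. The identity is trivial under another wiring, so their result does not separate the linear and non-linear complexity of any operator.

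\subsection{Our Result}

Our first theorem weakens both hypotheses in \eqref{eq:ko-hyp}, and it holds for almost all choices of rows.

\begin{theorem}[Main, lower bound]\label{thm:lower}
Let $\cS\subseteq\F_2^n$ and $1\le t\le s\le m/16$, and suppose that
\begin{equation}\label{eq:hyp}
\Big(t\log\frac{2es}{t}+4\Big)\Big(1+\frac{2^{t+3}s}{m}\Big)\le\frac{\log|\cS|}{4}.
\end{equation}
Then at most a $|\cS|^{-m/4}$ fraction of the matrices $M\in\cS^m$ have a data structure with space $s$ and $t$ adaptive probes.
\end{theorem}

\begin{corollary}\label{cor:lower}
Let $n\le s\le m/16$ and $\nu=n/\log(2s/n)$. With probability $1-2^{-\Omega(mn)}$, a random $M\in\F_2^{m\times n}$ requires
\[
t\ge\Omega(\min\{\log(m/s)+\log\nu,\ \nu\}).
\]
\end{corollary}

For example, when $m$ is polynomial in $n$ and $s=m/16$, the corollary gives $\Omega(\log n)$ where \eqref{eq:ko} gives a constant. The term $\nu$ is optimal for $2n\le s\le 2^n$: cut $X$ into blocks of $\lfloor\log(s/n)\rfloor$ bits and store all parities of each block. In that range the query time is therefore $\Theta(\nu)$ whenever $m\ge 16s\cdot2^{\nu}$.

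Our second theorem shows that the other term cannot be raised to any fixed power of $n$.

\begin{theorem}[Main, upper bound]\label{thm:upper}
For all $\eps\in(0,1)$ and $c>0$ there is a constant $C$ such that, for all large $n$, \emph{every} $M\in\F_2^{m\times n}$ has a non-adaptive data structure with $s\le m/n^c$ and
\begin{enumerate}
\item[(a)] $t\le n^\eps$, if $m\ge n^C$;
\item[(b)] $t\le 2^{C\log^{2/3}n}$, if $\log m\ge 2^{C\log^{2/3}n}$.
\end{enumerate}
The addresses probed do not depend on $M$.
\end{theorem}

\subsubsection{Implications}

\paragraph{Static Data Structures}
Take $m=\lceil n^C\rceil$ in part (a), so that $s=m^{1-\Omega(1)}$. A random operator then needs $\Omega(n/\log n)$ probes with linear pre-processing, but only $n^\eps$ probes in general. Taking $c=1$ also shows that no bound $t\ge(m/s)^{\eps}$ holds with an absolute constant $\eps>0$.

\paragraph{Circuit Complexity}
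Every $n\times n$ operator has a depth-2 circuit with arbitrary gates and $O(n^{2-\delta})$ wires (Theorem~\ref{thm:circuit}). This answers the question of \cite{JS10} in the negative and refutes the Linearization Conjecture of \cite{JS11}. It also gives an $O(n^{1-\delta})$-bit protocol for three-party pointer jumping (Corollary~\ref{cor:pj}).

\paragraph{Multiphase Communication Game}
For the game, our upper and lower bounds meet.

\begin{theorem}\label{thm:game}
If $1\le s\le m/16$, then $\MP(m,n,s)\ge\Omega(\min\{n,\log(nm/s)\})$. Moreover, for every $\gamma\in(0,1]$ there is $\gamma'>0$ such that, if $m\ge2^{n^\gamma}$ and $16\le m/s\le2^{n^{\gamma'}}$, then
\[
\MP(m,n,s)=\Theta_\gamma(\log(nm/s)).
\]
\end{theorem}

So the logarithmic dependence on $m/s$ in Ko's theorem is the truth for this game. This includes the case $m=2^{n^{1/3}}$ highlighted in \cite{Ko25}, for $m/s$ in the stated range.

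\paragraph{What Remains Open}
For data structures with $m=n^C$ and $s=m/n^c$, a gap remains between $\log n$ and $n^\eps$. Our constants $C$ and $1/\delta$ are very large. In particular, we do not reach $s=m^{0.99}$, and we do not refute \Patrascu's original conjecture, in which the advice is much shorter than ours.

\subsubsection{Technical Contribution}

For the lower bound, we record the memory on many random inputs and describe each row of $M$ by a few leaves of its decision tree. Using the most likely leaf is Ko's idea \cite{Ko25}. We use several leaves, and we replace his min-entropy analysis by a direct encoding of $M$.

For the upper bound, we give each query a \emph{type}, which specifies a short linear sketch of $X$. We expand the row of the query in a spanning set that depends on its type. Each of these spanning forms is unknown to the query itself, but can be read from the sketches of many other queries. The queries thus form an index coding instance with side information of our own design, and we solve it in odd characteristic. The answer becomes a table entry plus a function of the sketch. We then take tensor powers. The sketch shrinks geometrically, and the table terms coming from all the spanning forms can be added into the same few tables.

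Several ingredients are borrowed. The low-rank matrix in Lemma~\ref{lem:gadget} is of Frankl--Wilson type \cite{FW81}, used as in \cite{Alo98,LS09}. Shifting by a query-dependent vector while working in two characteristics is inspired by private information retrieval and conditional disclosure of secrets \cite{DG16,LVW17}. Index coding across rows under a fixed wiring appears in \cite{PRS97}. Splitting a Kronecker power by the number of low-rank factors comes from work on non-rigidity \cite{AW17,Alm21}. The new parts are the system of types in Lemma~\ref{lem:gadget} and its use for an arbitrary operator in Lemma~\ref{lem:decomp}.

\section{Preliminary}

Logarithms are in base 2. A \emph{data structure} for $M$ consists of a map $U:\F_2^n\to\{0,1\}^s$ and, for each $i\in[m]$, a decision tree of depth at most $t$ that outputs $\ip{M_i,X}$ on $U(X)$ for every $X$. The map and the trees may depend on $M$ arbitrarily. We write $\chi_v(X)=(-1)^{\ip{v,X}}$, and $\mathbf e_j$ for the $j$-th unit vector.

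\subsection{Information Theory and Probability}

We write $\Ent$ for Shannon entropy. The first fact follows from Jensen's inequality.

\begin{fact}\label{fact:list}
If $A$ always lies in a finite set $\cL(B)$ determined by $B$, then $\Ent(A\mid B)\le\log\E|\cL(B)|$.
\end{fact}

\begin{fact}[Hoeffding's Inequality]\label{fact:hoeffding}
A sum of $\ell$ independent $\{0,1\}$-valued random variables exceeds its mean by $r\ge0$ or more with probability at most $\exp(-2r^2/\ell)$.
\end{fact}

\begin{claim}\label{cl:parseval}
Let $E\subseteq\F_2^n$ have density $\mu>0$, and let $X$ be uniform in $\F_2^n$. At most $4/\mu$ vectors $v$ satisfy $\Pr[X\in E,\ \ip{v,X}=1]<\mu/4$.
\end{claim}
\begin{proof}
Such a $v$ has $\E[1_E(X)\chi_v(X)]>\mu/2$. By Parseval's identity, the squares of these coefficients over all $v$ sum to $\mu$.
\end{proof}

\subsection{Tensors and Tables}

For $V=\F_2^k$ we identify $V^{\otimes\ell}$ with $\F_2^{[k]^\ell}$. A \emph{pure tensor} is a vector $v_1\otimes\dots\otimes v_\ell$, and there are at most $2^{k\ell}$ of them.

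Let $p$ be an odd prime and put $w=\lceil\log p\rceil$. For $y\in\F_2$, let $\lift{y}\in\{0,1\}$ be the same bit viewed as an integer or as an element of $\F_p$. A matrix $A$ indexed by $\Gamma\times\Gamma$ acts on functions $f:\Gamma\to\F_p$ by $(Af)(\sigma)=\sum_{\sigma'}A(\sigma,\sigma')f(\sigma')$.

\begin{definition}[Tables]
Let $\Pi$ be a family of maps with a common finite domain $\Gamma$. Then $\Tab(\Pi)$ is the $\F_p$-vector space of all functions $\sum_{\pi\in\Pi}T_\pi\circ\pi$, where each \emph{table} $T_\pi:\pi(\Gamma)\to\F_p$ is arbitrary.
\end{definition}

A function in $\Tab(\Pi)$ can be stored in $w\sum_{\pi}|\pi(\Gamma)|$ bits. It can be evaluated at $\sigma$ by reading $w|\Pi|$ bits, whose addresses depend only on $\sigma$.

\section{Main Proof}

Section~\ref{sec:lower} proves the lower bounds. The rest of this section proves Theorem~\ref{thm:upper}.

\subsection{Compression and the Lower Bound}\label{sec:lower}

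One argument covers both data structures and the game. A \emph{test} $\tau$ consists of an output bit $o(\tau)$ and a set of pairs $(X,U)\in\F_2^n\times\{0,1\}^s$, which are said to \emph{pass} it.

Fix sets of tests $\cT_1,\dots,\cT_m$. Call $M$ \emph{$t$-certified} if there is a map $U_M:\F_2^n\to\{0,1\}^s$ and, for each $i$, a family of at most $2^t$ tests from $\cT_i$ with the following property. For every $X$, the pair $(X,U_M(X))$ passes exactly one test of the family, and the output bit of that test is $\ip{M_i,X}$.

\begin{lemma}[Compression]\label{lem:compress}
Let $\lambda=\log|\cS|$ and $1\le s\le m/16$. Suppose that $|\cT_i|\le2^a$ for all $i$, where $a\ge t$, and that
\[
(a+3)(1+2^{t+3}s/m)\le\lambda/4 .
\]
Then at most $2^{3m\lambda/4}$ matrices in $\cS^m$ are $t$-certified.
\end{lemma}
\begin{proof}
Put $\mu=16s/m\le1$ and $K=\lfloor m\lambda/(4s)\rfloor$. Then $\mu K\ge4\lambda-\mu\ge3\lambda$.

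Fix a map $U_M$ and families of tests for each certified $M\in\cS^m$. Let $T_i$ list the $\lceil\mu2^t\rceil$ tests of the $i$-th family that are passed by the most inputs $X$, with repetitions if the family is smaller. Let $E_i$ be the set of $X$ for which $(X,U_M(X))$ passes a test in $T_i$. The family partitions $\F_2^n$ into at most $2^t$ parts, so $E_i$ has density at least $\max\{\mu,2^{-t}\}$.

Choose $M$ uniformly among the certified matrices, assuming there is one. Independently, choose $\vec X=(X_1,\dots,X_K)$ uniformly, and put $U_j=U_M(X_j)$ and $\vec U=(U_1,\dots,U_K)$. Let $\cL_i$ be the set of $v\in\cS$ such that $\ip{v,X_j}=o(\tau)$ whenever $(X_j,U_j)$ passes some $\tau\in T_i$. This set is determined by $(\vec X,\vec U,T_i)$, and it contains $M_i$.

Condition on $M$. A vector $v\in\cS$ lies in $\cL_i$ exactly when no $X_j\in E_i$ has $\ip{v+M_i,X_j}=1$. By Claim~\ref{cl:parseval}, all but $4\cdot2^t$ vectors $v$ lie in $\cL_i$ with probability at most $(1-\mu/4)^K\le e^{-3\lambda/4}\le2^{-\lambda}$. Hence $\E|\cL_i|\le4\cdot2^t+1\le2^{t+3}$. By the chain rule and Fact~\ref{fact:list},
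\begin{align*}
\Ent(M)=\Ent(M\mid\vec X)&\le\Ent(\vec U)+\sum_i\Ent(T_i)+\sum_i\Ent(M_i\mid\vec X,\vec U,T_i)\\
&\le Ks+m\big(a\lceil\mu2^t\rceil+t+3\big)\\
&\le m\lambda/4+m(a+3)(2+\mu2^t)\ \le\ 3m\lambda/4 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Pad the decision trees so that each path reads exactly $t$ distinct cells. A leaf is then a test, specified by $t$ addresses, their contents, and an output bit. There are $2^{t+1}\binom st\le2^a$ such tests, where $a=t\log(2es/t)+1$. Every matrix with a data structure is $t$-certified, so Lemma~\ref{lem:compress} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
A non-zero row needs at least one probe. So it suffices to verify \eqref{eq:hyp} when $1\le t\le c_0\min\{\nu,\log(\nu m/s)\}$, for a small absolute constant $c_0\le1/8$. Put $D=\log(2s/n)\ge1$ and $\xi=t/\nu\le c_0$. Since $t=\xi n/D$ and $1/n\le\xi$,
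\[
\frac1n\Big(t\log\frac{2es}t+4\Big)=\frac\xi D\Big(D+\log\frac{eD}\xi\Big)+\frac4n\le\xi\Big(6+\log\frac e\xi\Big)=O(\sqrt\xi).
\]
If $2^t\le m/s$, the left side of \eqref{eq:hyp} is therefore $O(\sqrt{c_0}\,n)$. Otherwise $t\le c_0\log\nu+c_0t$, so $t\le2c_0\log\nu$. Then $2^t\sqrt\xi\le\nu^{1/4}\sqrt{2c_0\log\nu/\nu}=O(\sqrt{c_0})$, and the left side is again $O(\sqrt{c_0}\,n)$. This is at most $n/4$ for small $c_0$.
\end{proof}

\subsection{Combinatorial Lemma}

Fix integers $k,d\ge1$ and $q\ge2$, and a prime $p>2d$. Put $h=2dq$ and $V=\F_2^k$.

For a string $\alpha\in[q]^{2d}$, let $u_\alpha\in\F_2^h$ be the indicator vector of $\{(j,\alpha_j):j\in[2d]\}\subseteq[2d]\times[q]$. Let $\agr(\alpha,\alpha')$ be the number of positions where $\alpha$ and $\alpha'$ agree. Then
\[
\ip{u_\alpha,u_{\alpha'}}=\agr(\alpha,\alpha')\bmod 2,\qquad\text{and in particular}\quad\ip{u_\alpha,u_\alpha}=0 .
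\]

\begin{definition}[Types]
A \emph{type} is a pair $\sigma=(H,\alpha)$ in $\Gamma=\F_2^{h\times k}\times[q]^{2d}$. We write $R_\sigma\subseteq V$ for the row space of $H$, and $z_\sigma=H^{\top}u_\alpha\in R_\sigma$.
\end{definition}

Note that $2^k\le|\Gamma|\le2^{h(k+1)}$. The sketch $Hx$ of a vector $x\in V$ reveals $\ip{v,x}$ for all $v\in R_\sigma$. In the next lemma, $b+z_\sigma$ is a form that type $\sigma$ wants to learn. Part (ii) says that the matrix $N_b$ only involves wanted forms that the sketch of $\sigma$ reveals.

\begin{lemma}\label{lem:gadget}
For every $b\in V$ there are $\Gamma\times\Gamma$ matrices $A_b,N_b$ over $\F_p$ with $A_b+N_b=I$, and a family $\Pi_b$ of at most $4^d$ maps on $\Gamma$, each taking $|\Gamma|/q^d$ values, such that:
\begin{enumerate}
\item[(i)] $A_bf\in\Tab(\Pi_b)$ for every $f:\Gamma\to\F_p$;
\item[(ii)] if $N_b(\sigma,\sigma')\ne0$, then $b+z_{\sigma'}\in R_\sigma$.
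\end{enumerate}
\end{lemma}
\begin{proof}
Consider the polynomial
\[
\varphi(y)=\prod_{j=0}^{d-1}\frac{y-2j}{2d-2j}\in\F_p[y].
\]
It is well defined because $p>2d$. It has degree $d$, vanishes at $0,2,\dots,2d-2$, and satisfies $\varphi(2d)=1$.

For $\sigma=(H,\alpha)$ put $\Phi_b(\sigma)=H+u_\alpha b^{\top}$. The map $\sigma\mapsto(\Phi_b(\sigma),\alpha)$ is a bijection of $\Gamma$. For $\sigma'=(H',\alpha')$ define
\[
A_b(\sigma,\sigma')=\begin{cases}\varphi(\agr(\alpha,\alpha'))&\text{if }\Phi_b(\sigma)=\Phi_b(\sigma'),\\0&\text{otherwise,}\end{cases}
\qquad N_b=I-A_b .
\]
Let $\Pi_b$ consist of the maps $\sigma\mapsto(\Phi_b(\sigma),\alpha|_T)$ for $T\subseteq[2d]$ with $|T|=d$. There are $\binom{2d}{d}\le4^d$ of them, and each takes $|\Gamma|/q^d$ values.

(i) Fix $\sigma'$. The value $\varphi(\agr(\alpha,\alpha'))$ is a polynomial of degree at most $d$ in the indicators of the events $\alpha_j=\alpha'_j$. Each of its monomials depends on at most $d$ symbols of $\alpha$. So every column of $A_b$ lies in $\Tab(\Pi_b)$, and hence so does $A_bf$.

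(ii) The diagonal of $N_b$ is zero. If $N_b(\sigma,\sigma')\ne0$, then $\sigma\neq\sigma'$ and $\Phi_b(\sigma)=\Phi_b(\sigma')$, which forces $\alpha\ne\alpha'$. Also $\varphi(\agr(\alpha,\alpha'))\ne0$, so $\agr(\alpha,\alpha')$ is odd. Since $H'=H+(u_\alpha+u_{\alpha'})b^{\top}$,
\[
z_{\sigma'}=H'^{\top}u_{\alpha'}=H^{\top}u_{\alpha'}+\big(\ip{u_\alpha,u_{\alpha'}}+\ip{u_{\alpha'},u_{\alpha'}}\big)b=H^{\top}u_{\alpha'}+b .
\]
Thus $b+z_{\sigma'}=H^{\top}u_{\alpha'}\in R_\sigma$.
\end{proof}

\subsection{Decomposing an Arbitrary Operator}

Keep the parameters above, and fix integers $g\ge1$ and $1\le r\le\ell$. Assume also that $p>g(k+1)^\ell$. The input is $X=(X^1,\dots,X^g)$, with blocks $X^\iota\in V^{\otimes\ell}$. A \emph{batch} is a matrix with one row $M_{\vs}$ for each $\vs=(\sigma_1,\dots,\sigma_\ell)\in\Gamma^\ell$. The rows are arbitrary vectors of length $gk^\ell$. Put
\[
B=|\Gamma|^\ell\le2^{h(k+1)\ell},\qquad P=\binom\ell r\big((k+1)4^d\big)^r .
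\]
A pure tensor $v_1\otimes\dots\otimes v_\ell$ is \emph{$\vs$-light} if $v_j\in R_{\sigma_j}$ for all but at most $r-1$ indices $j$.

\begin{lemma}[Decomposition]\label{lem:decomp}
There is a family $\Pi$ of at most $P$ maps on $\Gamma^\ell$, each taking $B/q^{dr}$ values, with the following property. For every batch $M$ and input $X$ there are functions $F,G:\Gamma^\ell\to\F_p$ such that:
\begin{enumerate}
\item[(i)] $\ip{M_{\vs},X}$ is the parity of the representative of $F(\vs)+G(\vs)$ in $\{0,\dots,p-1\}$;
\item[(ii)] $F\in\Tab(\Pi)$;
\item[(iii)] $G(\vs)$ is an $\F_p$-linear combination of the values $\lift{\ip{v,X^\iota}}$, for $\vs$-light $v$ and $\iota\in[g]$. The coefficients depend only on $M$ and $\vs$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cB=\{0,\mathbf e_1,\dots,\mathbf e_k\}\subseteq V$. For any type $\sigma$, the vectors $b+z_\sigma$ with $b\in\cB$ span $V$, because $\mathbf e_j=(\mathbf e_j+z_\sigma)+(0+z_\sigma)$. So for each $\vs$, the tensors
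\[
\beta_{\vb}(\vs)=(b_1+z_{\sigma_1})\otimes\dots\otimes(b_\ell+z_{\sigma_\ell}),\qquad\vb\in\cB^\ell,
\]
span $V^{\otimes\ell}$. Write block $\iota$ of the row $M_{\vs}$ as $\sum_{\vb}\mu_{\iota,\vb}(\vs)\beta_{\vb}(\vs)$, with coefficients $\mu_{\iota,\vb}(\vs)\in\{0,1\}$. Define
\[
y_{\vb}(\vs)=\sum_{\iota=1}^g\mu_{\iota,\vb}(\vs)\,\lift{\ip{\beta_{\vb}(\vs),X^\iota}},\qquad Y=\sum_{\vb\in\cB^\ell}y_{\vb}.
\]
Computed over the integers, $Y(\vs)$ lies between $0$ and $g(k+1)^\ell<p$, and its parity is $\ip{M_{\vs},X}$. From now on we regard $y_{\vb}$ and $Y$ as $\F_p$-valued.

For $L\subseteq[\ell]$, let $D_{L,\vb}$ be the Kronecker product whose $j$-th factor is $A_{b_j}$ for $j\in L$ and $N_{b_j}$ for $j\notin L$. Expanding $I=\bigotimes_j(A_{b_j}+N_{b_j})$ gives $\sum_LD_{L,\vb}=I$ for each $\vb$. Set
\[
F=\sum_{\vb}\sum_{|L|\ge r}D_{L,\vb}\,y_{\vb},\qquad G=\sum_{\vb}\sum_{|L|<r}D_{L,\vb}\,y_{\vb}.
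\]
Then $F+G=Y$, which proves (i).

A map in $\Pi$ is specified by a set $J\subseteq[\ell]$ of size $r$ and a map $\pi_j\in\bigcup_{b\in\cB}\Pi_b$ for each $j\in J$. It replaces $\sigma_j$ by $\pi_j(\sigma_j)$ for $j\in J$ and keeps the other coordinates. There are at most $P$ such maps, and each takes $B/q^{dr}$ values.

Suppose $|L|\ge r$, and choose $J\subseteq L$ of size $r$. Every column of $D_{L,\vb}$ is a product $\prod_jf_j(\sigma_j)$, and $f_j\in\Tab(\Pi_{b_j})$ for $j\in J$ by Lemma~\ref{lem:gadget}(i). Multiplying out shows that the column lies in $\Tab(\Pi)$. Since $\Tab(\Pi)$ is a vector space, (ii) follows.

Suppose $|L|<r$. Then
\[
(D_{L,\vb}\,y_{\vb})(\vs)=\sum_{\vs'}\sum_{\iota}D_{L,\vb}(\vs,\vs')\,\mu_{\iota,\vb}(\vs')\,\lift{\ip{\beta_{\vb}(\vs'),X^\iota}}.
\]
If $D_{L,\vb}(\vs,\vs')\ne0$, then $N_{b_j}(\sigma_j,\sigma'_j)\ne0$ for every $j\notin L$. Lemma~\ref{lem:gadget}(ii) gives $b_j+z_{\sigma'_j}\in R_{\sigma_j}$ for these $j$. So $\beta_{\vb}(\vs')$ is $\vs$-light, which proves (iii).
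\end{proof}

\subsection{Combining the Lemmas}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
In both parts we take $g=1$, $k=2^d$ and $\ell=\lceil(\log n)/d\rceil$, and we pad $X$ with zeros to length $\bar n=k^\ell<kn$. By Bertrand's postulate we may take $p$ in $((k+1)^\ell,2(k+1)^\ell]$. Then $p>2d$, and $w=O(\log n)$ for the values of $d$ below.

Suppose $m\ge B$. Add zero rows until $B$ divides the number of rows, which leaves at most $2m$ rows, and divide them into batches.

\begin{Protocol}
\begin{enumerate}
\item \emph{Pre-processing.} Store $\ip{v,X}$ for every pure tensor $v$. For each batch, store the tables of the function $F$ from Lemma~\ref{lem:decomp}.
\item \emph{Query $\vs$ of a batch}, where $\sigma_j=(H_j,\alpha_j)$. Read $F(\vs)$ from the tables of that batch.
\item For each $L\subseteq[\ell]$ of size $r-1$, read $\ip{v,X}$ for all pure tensors $v$ whose $j$-th factor is a unit vector for $j\in L$ and a row of $H_j$ for $j\notin L$.
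\item Compute $G(\vs)$, and output the parity of the representative of $F(\vs)+G(\vs)$.
\end{enumerate}
\caption{A non-linear data structure for an arbitrary operator}
\end{Protocol}

The tensors in Step 3 span every $\vs$-light tensor over $\F_2$. So Step 4 is possible, and correct, by Lemma~\ref{lem:decomp}. The addresses depend only on the query index. Since $2^{k\ell}\le B$,
\begin{equation}\label{eq:cost}
t\le Pw+\binom{\ell}{r-1}k^{r-1}h^\ell,\qquad s\le\frac{2mPw}{q^{dr}}+B .
\end{equation}

(a) Put $\theta=\eps/8$ and $q=2^{\lceil(c+1)/\theta\rceil}$. Choose a constant $d$ so large that $2h=4dq\le2^{\theta d}$, and put $r=\lceil\theta\ell\rceil$. Then $(2h)^\ell\le\bar n^\theta$, and
\begin{gather*}
\binom\ell{r-1}k^{r-1}h^\ell\le(2h)^\ell k^{\theta\ell}\le\bar n^{2\theta},\qquad q^{dr}\ge2^{(c+1)d\ell}\ge n^{c+1},\\
P\le2^\ell(2k^3)^r\le(2h)^\ell k^{3\theta\ell+3}\le k^3\bar n^{4\theta}.
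\end{gather*}
By \eqref{eq:cost}, $t=O(n^{\eps/2}\log n)$ and $s\le o(m/n^c)+B$. As $h$ and $k$ are constants, $B=n^{O(1)}$. Choose $C$ with $n^C\ge2Bn^c$.

(b) Put $r=1$, $d=\lceil\log^{2/3}n\rceil$ and $q=2^{\lceil(c+1)(\log n)/d\rceil}$, so that $q^d\ge n^{c+1}$. Both $\ell$ and $\log h$ are $O(\log^{1/3}n)$. Hence $h^\ell$, $P=\ell(k+1)4^d$ and $\log B$ are all at most $2^{O(\log^{2/3}n)}$. Now \eqref{eq:cost} gives the claim.
\end{proof}

\section{Wire Upper Bound for Circuits with Arbitrary Gates}

\subsection{Circuits with Arbitrary Gates}

A depth-2 circuit has $n$ inputs, a middle layer and $n$ output gates. Each gate computes any Boolean function of its incoming wires, and an output gate may read both middle gates and inputs. The \emph{width} is the number of middle gates. The \emph{degree} is the largest number of inputs wired directly to one output gate. This is Valiant's common bits model \cite{Val77}.

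\subsubsection{Previous Results}

Jukna and Schnitger \cite{JS10} proved that some linear operators need $\Omega(n^2/\log n)$ wires if either the middle layer or the output layer is linear. They conjectured the same bound with no restriction on the gates. Their Linearization Conjecture \cite[Conjecture 1]{JS11} asserts that a depth-2 circuit for a linear operator can be made linear without substantially increasing its width or degree. The known wire lower bounds for linear operators with arbitrary gates are all of the form $n\cdot\mathrm{polylog}(n)$ or smaller \cite{GHKPV13,Ko25}.

\subsubsection{Our Result}

\begin{theorem}\label{thm:circuit}
There is $\delta>0$ such that, for all large $n$, every $M\in\F_2^{n\times n}$ is computed by a depth-2 circuit of width and degree at most $n^{1-\delta}$. The circuit has at most $3n^{2-\delta}$ wires, and its wiring does not depend on $M$.
\end{theorem}

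Together with Proposition~\ref{prop:linear}, this refutes both conjectures, with almost every operator as a counterexample. Table~\ref{tab:result} gives the comparison.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Measure & Linear gates, random $M$ & Arbitrary gates, every $M$\\\hline
Wires in depth 2 & $\Theta(n^2/\log n)$ & $O(n^{2-\delta})$\\
Degree at width $n^{1-\delta}$ & $\Theta(n)$ & at most $n^{1-\delta}$\\\hline
\end{tabular}
\caption{Depth-2 circuits for $n\times n$ operators}\label{tab:result}
\end{table}

\paragraph{Pointer Jumping}
In three-party pointer jumping, the players hold $i\in[n]$, $f:[n]\to[n]$ and $X\in\{0,1\}^n$ on their foreheads. They speak once each, in that order, and must compute $X_{f(i)}$. The best earlier upper bound we know is $O(n\log\log n/\log n)$ \cite{PRS97,BS15}.

\begin{corollary}\label{cor:pj}
Three-party pointer jumping has a deterministic protocol with $O(n^{1-\delta})$ bits.
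\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:circuit} to the matrix with rows $M_i=\mathbf e_{f(i)}$. The first player sees $(f,X)$ and announces the values of the middle gates. The second sees $(i,X)$ and announces the inputs wired to output $i$, which is possible because the wiring does not depend on $f$. The third sees $(i,f)$ and evaluates that output gate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:circuit}}

We can no longer afford to store all pure tensors. Instead, we show that the light tensors have a small common support modulo a fixed small subspace. For $S\subseteq[k]$, let $V_S\subseteq V$ be the space of vectors supported on $S$.

\begin{claim}\label{cl:cover}
Let $k=\binom{h+2}2$. There is a subspace $W\subseteq V$ of dimension $k-h-1$ such that every subspace $R\subseteq V$ of dimension at most $h$ lies in $W+V_S$ for some $S$ of size $h$.
\end{claim}
\begin{proof}
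Exactly $k$ vectors of $\F_2^{h+1}$ have weight 1 or 2. Let the linear map $\psi:V\to\F_2^{h+1}$ send the unit vectors bijectively to them, and put $W=\ker\psi$. As $\psi$ is onto, $\dim W=k-h-1$.

The space $\psi(R)$ lies in a hyperplane $\{y:\ip{a,y}=0\}$. Choose $j_0$ with $a_{j_0}=1$. The $h$ vectors $\mathbf e_j+a_j\mathbf e_{j_0}$ with $j\ne j_0$ form a basis of this hyperplane, and each has weight 1 or 2. Let $S$ index the unit vectors that $\psi$ sends to them. Then $\psi(R)\subseteq\psi(V_S)$, as required.
\end{proof}

\paragraph{Parameters}
Take $q=8$, $d=50$, $h=800$ and $k=\binom{802}2$, so that $k+1<2^{19}$. Let $\ell$ be the largest multiple of $3k$ with $2^{h(k+1)\ell}\le n$, and put $r=\ell/(3k)$. Then $\ell$ and $r$ are $\Theta(\log n)$, and $k^\ell\le B\le n$.

Put $g=\lceil n/k^\ell\rceil$, and pad $X$ with zeros to length $gk^\ell\le2n$. Choose $p$ in $(g(k+1)^\ell,2g(k+1)^\ell]$, so that $w=O(\log n)$. Pad $M$ to at most $2n$ rows, divide them into batches, and apply Lemma~\ref{lem:decomp} to each batch.

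\paragraph{Computing $F$}
Each bit of each table becomes a middle gate. Using $\binom\ell r\le(3ek)^r$, the number of these gates is at most
\[
\frac{2nPw}{q^{dr}}\le2nw\big(3ek(k+1)\,2^{-50}\big)^r\le2nw\,2^{-8r}=n^{1-\Omega(1)}.
\]

\paragraph{Computing $G$}
Take $W$ from Claim~\ref{cl:cover}. For each type $\sigma$, fix a set $S_\sigma$ of size $h$ with $R_\sigma\subseteq W+V_{S_\sigma}$. Put
\[
r_1=3r(k-h-1)+r,\qquad r_2=3rh+r,\qquad\zeta=\exp(-2r^2/\ell)=n^{-\Omega(1)}.
\]
Let $\cW\subseteq V^{\otimes\ell}$ be spanned by the pure tensors with at least $r_1$ factors in $W$. Let $\cI_{\vs}$ be the set of coordinates $\kappa\in[k]^\ell$ such that $\kappa_j\in S_{\sigma_j}$ for at least $r_2$ indices $j$.

Extend a basis of $W$ to a basis of $V$. Then $\cW$ is spanned by the products of basis vectors with at least $r_1$ factors from $W$. A random product of basis vectors has $\ell(k-h-1)/k=r_1-r$ such factors on average. Similarly, a random $\kappa$ has $\kappa_j\in S_{\sigma_j}$ for $\ell h/k=r_2-r$ indices on average. Fact~\ref{fact:hoeffding} gives
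\[
\dim\cW\le\zeta k^\ell,\qquad|\cI_{\vs}|\le\zeta k^\ell .
\]

Now let $v$ be $\vs$-light. At least $\ell-r+1$ of its factors lie in the corresponding $R_{\sigma_j}$. Write each of these as a vector of $W$ plus a vector of $V_{S_{\sigma_j}}$, and multiply out. Since $r_1+r_2=\ell-r$, every resulting term has either at least $r_1$ factors in $W$, or at least $r_2$ factors in the corresponding $V_{S_{\sigma_j}}$. A term of the first kind lies in $\cW$, and a term of the second kind is supported on $\cI_{\vs}$. Hence $v$ is a vector of $\cW$ plus a vector supported on $\cI_{\vs}$.

Add a middle gate $\ip{v',X^\iota}$ for each block $\iota$ and each $v'$ in a fixed basis of $\cW$. Wire each output with index $\vs$ directly to the coordinates $\cI_{\vs}$ of every block. This adds at most $2\zeta n$ middle gates and gives degree at most $2\zeta n$. The output gate can now determine $\ip{v,X^\iota}$ for all light $v$ and all $\iota$, so it can compute $G(\vs)$.

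\paragraph{Conclusion}
Connect every middle gate to all inputs and all outputs. Each output gate knows $F(\vs)$ and $G(\vs)$, and hence the answer. The width and the degree are at most $n^{1-\delta}$ for some constant $\delta>0$, so there are at most $3n^{2-\delta}$ wires. No choice of wires depended on $M$. \qed

\section{Tight Bound for the Multiphase Game}

This section proves Theorem~\ref{thm:game}. Put $\Delta=\log(nm/s)$, and assume that $n$ is large.

\subsection{Lower Bound}

Fix a protocol of cost $t$, and let $\cT_i$ be the set of its transcripts on query $i$, so that $|\cT_i|\le2^t$. A pair $(X,U)$ passes a transcript if Bob's bits in it are the ones he would send on $(X,i,U)$. The output bit of a transcript is its last bit.

For any $M$, each pair passes exactly one of the transcripts consistent with Alice's strategy on $(M,i)$. So \emph{every} $M$ is $t$-certified. Lemma~\ref{lem:compress}, with $a=t$ and $\cS=\F_2^n$, therefore forces
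\[
(t+3)(1+2^{t+3}s/m)>n/4 .
\]
If $t\le\min\{n/8,\Delta/4\}$, the left side is at most
\[
n/8+3+O(4^ts/m)\le n/8+O(\sqrt n),
\]
a contradiction.

\subsection{Upper Bound}

We apply Lemma~\ref{lem:decomp}, and then use Lemma~\ref{lem:gadget} once more to shorten the sketch. Put $\ell=\lceil2/\gamma\rceil$ and $\gamma'=\gamma/(2\ell+2)$, so that $\Delta\le2n^{\gamma'}$. Hidden constants may depend on $\gamma$.

\paragraph{Parameters}
The first system of types $\Gamma$ has $k=\lceil n^{1/\ell}\rceil$, $q=8$, $d=\lceil\Delta\rceil$ and $h=16d$. We take $g=r=1$ and pad $X$ to length $k^\ell$. The second system $\Gamma'$ has parameters $k'=h^\ell$, $q'=8$, $d'=h\ell+d$ and $h'=16d'$. We write $A'_b,N'_b,\Pi'_b$ for the objects that Lemma~\ref{lem:gadget} gives for it. Both systems use one prime $p>\max\{2d',(k+1)^\ell\}$, chosen with $w=O(\log n)$.

We have
\[
\log|\Gamma^\ell\times\Gamma'|\le\ell h(k+1)+h'(h^\ell+1)=O(\Delta n^{\gamma/2}+\Delta^{\ell+1})=o(n^\gamma).
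\]
So after padding to at most $2m$ rows, we can divide the rows into groups indexed by $\Gamma^\ell\times\Gamma'$. We describe the protocol within one group.

\paragraph{First Step}
For each fixed $\rho\in\Gamma'$, the rows $(\vs,\rho)$ form a batch. Lemma~\ref{lem:decomp} gives values $F(\vs,\rho)$ and $G(\vs,\rho)$. The tables for $F$ use at most $P/q^d=\ell(k+1)2^{-d}$ field elements per row.

Write $\sigma_j=(H_j,\alpha_j)$, and let $Z_{\vs}=(H_1\otimes\dots\otimes H_\ell)X\in\F_2^{k'}$. Let $\cC$ be the set of pure tensors in $(\F_2^h)^{\otimes\ell}$. It contains $0$ and has size at most $2^{h\ell}$.

Since $r=1$, a $\vs$-light tensor has the form $v=\bigotimes_jH_j^{\top}b_j$. Then $\ip{v,X}=\ip{b,Z_{\vs}}$, where $b=\bigotimes_jb_j\in\cC$. In $\F_p$ we have $\lift{\ip{b,Z}}=(\chi_0(Z)-\chi_b(Z))/2$. So Lemma~\ref{lem:decomp}(iii) gives
\[
G(\vs,\rho)=\sum_{b\in\cC}\eta_b(\vs,\rho)\,\chi_b(Z_{\vs}),
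\]
with coefficients $\eta_b(\vs,\rho)\in\F_p$ that do not depend on $X$.

\paragraph{Second Step}
Now fix $\vs$, and write $Z=Z_{\vs}$. Define functions on $\Gamma'$ by
\[
f_b(\rho)=\eta_b(\vs,\rho)\,\chi_{b+z_\rho}(Z),\qquad F'=\sum_{b\in\cC}A'_bf_b,\qquad G'=\sum_{b\in\cC}N'_bf_b .
\]
Since $A'_b+N'_b=I$,
\begin{equation}\label{eq:second}
G(\vs,\rho)=\chi_{z_\rho}(Z)\big(F'(\rho)+G'(\rho)\big).
\end{equation}
By Lemma~\ref{lem:gadget}(i), $F'\in\Tab(\bigcup_{b\in\cC}\Pi'_b)$. These tables use at most $2^{h\ell}4^{d'}8^{-d'}=2^{-d}$ field elements per row.

Write $\rho=(H_\rho,\alpha_\rho)$. By Lemma~\ref{lem:gadget}(ii), $G'(\rho)$ involves only values $\chi_v(Z)$ with $v\in R_\rho$. Also $z_\rho\in R_\rho$. So anyone who knows $M$ and the query can compute both $G'(\rho)$ and $\chi_{z_\rho}(Z)$ from the $h'$ bits $H_\rho Z$.

\begin{Protocol}
\begin{enumerate}
\item Merlin sends Bob all tables of all the functions $F$ and $F'$.
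\item On query $(\vs,\rho)$, Bob sends $F(\vs,\rho)$, $F'(\rho)$ and $H_\rho Z_{\vs}$.
\item Alice recovers $G(\vs,\rho)$ from \eqref{eq:second} and announces the answer using Lemma~\ref{lem:decomp}(i).
\end{enumerate}
\caption{A protocol for the Multiphase Game}
\end{Protocol}

Bob does not need $M$ in Step 2. Since $\ell\ge2$ and $2^{-d}\le s/(nm)$, Merlin's message has at most
\[
2mw\big(\ell(k+1)+1\big)2^{-d}\le O(\sqrt n\log n)\cdot s/n\le s
\]
bits. Alice and Bob exchange $2w+h'+1=O(\Delta)$ bits. This matches the lower bound, because $\Delta\le n$ in this range. \qed

\appendix
\section{Omitted Proof}

For completeness, we prove the standard counting bounds used in our separations.

\begin{proposition}\label{prop:linear}
A random $M\in\F_2^{m\times n}$ has the following properties with probability $1-2^{-\Omega(mn)}$.
\begin{enumerate}
\item[(a)] For a given $1\le s\le m/2$, every data structure whose $s$ cells are linear forms in $X$ has $t>n/(4\log(s+1))$.
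\item[(b)] If $m=n$, every linear depth-2 circuit of width at most $n/8$ has degree greater than $n/16$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Consider the cells that query $i$ reads on input $X=0$. On any input where all these forms vanish, the query follows the same path and outputs $0$. So $M_i$ lies in their span. The matrix is therefore described by $s$ forms and, for each row, a set of at most $t$ of them. This gives at most $2^{sn}(s+1)^{tm}$ matrices, which is at most $2^{3mn/4}$ when $t\le n/(4\log(s+1))$.

(b) A linear circuit of width at most $n/8$ and degree at most $n/16$ writes $M$ as a matrix of rank at most $n/8$ plus a matrix with at most $n/16$ ones per row. There are at most $2^{n^2/4}$ matrices of the first kind. There are at most $2^{0.34n^2}$ of the second, since the binary entropy of $1/16$ is below $0.34$.
\end{proof}

\end{document}
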